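\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{paralist}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}
\title{Rank and Heegaard genus in large Hempel distance}
\author{Claude}
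\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the rank of the fundamental group of a closed $3$-manifold equals its Heegaard genus whenever the manifold has a Heegaard splitting whose Hempel distance is large in terms of the genus. Nothing is assumed about the injectivity radius or the combinatorics of the gluing map. More generally, we describe all subgroups whose rank is at most a small multiple of the Hempel distance: they are free or of finite index. Applications include the classification of small generating sets, the rank and genus of finite covers, and the simple loop conjecture for surfaces of small genus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}
A Heegaard splitting of genus $g$ of a closed orientable $3$-manifold $M$ provides $g$ generators of $\pi_1(M)$. Waldhausen \cite{Wal78} asked whether the smallest such genus always equals the \emph{rank} of $M$, that is, the least number of generators of $\pi_1(M)$. This fails for some Seifert fibered spaces \cite{BZ84} and, as Li \cite{Li13} showed, for some hyperbolic manifolds. One expects nevertheless that rank and genus agree once the splitting is complicated enough.

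The standard measure of complexity for a splitting $M=H_1\cup_\Sigma H_2$ is its \emph{Hempel distance} $d$. This is the distance in the curve graph of $\Sigma$ between the sets $\cD_1,\cD_2$ of curves bounding disks in the two handlebodies. If $d\geq 3$, then $M$ is hyperbolic by \cite{Hem01} and the work of Perelman. When $d$ is large in terms of $g$, Hamenst\"adt and J\"ackel \cite{HJ22} construct the hyperbolic metric without the Ricci flow and bound its volume from below by a multiple of $d$. Their work belongs to the program of reading off the invariants of $M$ from the gluing data.

For embedded surfaces, large distance is known to force rigidity. There is no embedded incompressible surface of genus less than $d/2$ \cite{Har02}, and every Heegaard surface of genus less than $d/2$ is isotopic to $\Sigma$ or to a stabilization of $\Sigma$ \cite{ST06}. The proofs rely on embeddedness, and they do not apply to generating sets or subgroups.

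Algebraic analogues have been obtained under additional hypotheses. Namazi and Souto \cite{NS09} determined the rank and the minimal generating sets when the gluing map is a high power of a fixed generic pseudo-Anosov map. Biringer and Souto \cite{BS17} developed a structure theory for manifolds of bounded rank whose injectivity radius is bounded from below. Zevenbergen \cite{Zev26} showed that rank and genus agree for all but finitely many closed arithmetic manifolds of a given rank. For surface bundles, where the fiber is incompressible, a hypothesis in the curve graph is known to suffice \cite{BS19}.

Our first result needs no hypothesis besides the distance. Write $\iota_i:\pi_1(H_i)\to\pi_1(M)$ for the epimorphism induced by inclusion. Two $k$-tuples in $\pi_1(M)$ are \emph{Nielsen equivalent} if the corresponding homomorphisms from the free group $F_k$ differ by an automorphism of $F_k$.

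\begin{theorem}[Rank equals genus in large Hempel distance]\label{thm:rank}
For every $g\geq 2$ there is a number $R=R(g)$ with the following property. Let $M=H_1\cup_\Sigma H_2$ be a Heegaard splitting of genus $g$ and Hempel distance at least $R$.
\begin{enumerate}[i)]
\item The rank of $\pi_1(M)$ equals $g$.
\item For $k\leq 2g-2$, every generating $k$-tuple of $\pi_1(M)$ is Nielsen equivalent to $(\iota_i(x_1),\dots,\iota_i(x_g),1,\dots,1)$, where $i\in\{1,2\}$ and $x_1,\dots,x_g$ is a basis of $\pi_1(H_i)$.
\item Every proper subgroup of $\pi_1(M)$ of rank at most $2g-2$ is free.
\end{enumerate}
\end{theorem}

In particular, any closed $3$-manifold which maps onto such an $M$ with degree one has Heegaard genus at least $g$. Theorem \ref{thm:rank} is a special case of the following result, which can be viewed as an algebraic version of the theorems in \cite{Har02} and \cite{ST06}. As in these theorems, the admissible complexity grows linearly with the distance.

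\begin{theorem}[The lifting theorem]\label{thm:lift}
For every $g\geq 2$ there is a number $c=c(g)>0$ with the following property. Let $M=H_1\cup_\Sigma H_2$ be a Heegaard splitting of genus $g$ and Hempel distance $d$, let $1\leq k\leq cd$, and let $\rho:F_k\to\pi_1(M)$ be any homomorphism. Then $\rho=\iota_i\circ\sigma$ for some $i\in\{1,2\}$ and some homomorphism $\sigma:F_k\to\pi_1(H_i)$ such that
\begin{enumerate}[a)]
\item $\sigma(F_k)$ has finite index in $\pi_1(H_i)$, or
\item $\iota_i$ is injective on $\sigma(F_k)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Subgroups, covers and surfaces]\label{thm:cons}
For every $g\geq 2$ there is a number $c=c(g)>0$ such that the following holds for every manifold $M$ with a Heegaard splitting of genus $g$ and Hempel distance $d$.
\begin{enumerate}[i)]
\item Every subgroup of $\pi_1(M)$ of rank at most $cd$ is free or has finite index.
\item If $n(g-1)+1\leq cd$, then every connected cover of $M$ of degree $n$ has rank and Heegaard genus equal to $n(g-1)+1$.
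\item Every map to $M$ from a closed orientable surface of genus $h$ with $1\leq h\leq cd$ kills an essential simple closed curve.
\end{enumerate}
\end{theorem}

Part iii) confirms the simple loop conjecture in this range and extends Hartshorn's theorem, with a weaker constant, to singular surfaces.

The geometric input for these results is of independent interest. In \cite{HJ22}, product regions are found along segments of bounded combinatorics, and short geodesics along the rest of a geodesic in the curve graph. We show that there always is a single product region which is long even if Margulis tubes can be crossed for free.

\begin{theorem}[Wide product regions]\label{thm:wide}
For every $g\geq 2$ there is a number $c=c(g)>0$ with the following property. If $M$ has a Heegaard surface $\Sigma$ of genus $g$ and Hempel distance $d\geq 1/c$, then $M$ contains a submanifold $\Sigma\times[0,1]$ whose levels are isotopic to $\Sigma$, and such that every path between its two boundary components has length at least $cd$ outside of the tubes of $M$.
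\end{theorem}

Here a \emph{tube} is a Margulis tube whose core is shorter than a universal constant, fixed in Section \ref{sec:cells}. We make no attempt to optimize $c(g)$. We do not know whether $R$ can be chosen independently of $g$, and we do not prove that the two Nielsen classes in Theorem \ref{thm:rank} are distinct.

\subsection{Organization of the article and outline of the proofs}
The article has two parts. After the preliminaries in Section \ref{sec:setup}, the first part proves Theorem \ref{thm:wide}. We start from a sweepout of $M$ by Heegaard surfaces of bounded area, as in \cite{BCW04} and in the work of Brock and Souto described in \cite{Sou07}. Short curves on these surfaces travel from $\cD_1$ to $\cD_2$. However, the surfaces are not disjoint, so a priori this motion need not correspond to any motion in $M$.

In Section \ref{sec:depth} we show that the distance of a curve from $\cD_1\cup\cD_2$, when large, is an invariant of the framed knot which the curve defines in $M$. The proof uses Dehn surgery along a level curve, as in Section 14 of \cite{HJ22}. In Section \ref{sec:wide} this invariant allows us to select many disjoint surfaces from the sweepout and to show that they are parallel. The way we compare two surfaces is adapted from \cite{RS96,Joh10}, and the use of cells is similar to \cite{HM16}.

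The second part proves Theorem \ref{thm:lift}. We realize the relations of $\rho(F_k)$ by geodesic triangles and add these triangles one at a time. There is no bound on their number. Instead we show that at each stage they can be enclosed by a surface whose area is at most a multiple of $k$. This is done in Section \ref{sec:enclose} by shrinkwrapping, in the sense of Calegari--Gabai \cite{CG06} and Soma \cite{Som06}, in a cover of a domain whose boundary serves as a barrier. The bound comes from the tameness theorem \cite{Ago04,CG06}.

By the first part, a domain with small boundary area which fills little of the product region misses a spine of one of the handlebodies. This gives a lift of $\rho$. In Section \ref{sec:lift} we show that the enclosing domain keeps this property unless the lift has image of finite index. Section \ref{sec:cons} contains the proofs of Theorems \ref{thm:rank} and \ref{thm:cons}.

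\section{The basic set-up}\label{sec:setup}

This section fixes the notation and collects the tools used later.

\subsection{Notation}
Throughout, $M=H_1\cup_\Sigma H_2$ is a Heegaard splitting of genus $g\geq2$ and distance $d\geq 3$, and $M$ carries its hyperbolic metric. A \emph{Heegaard surface} is any piecewise smooth Heegaard surface of genus $g$ in $M$. A \emph{curve} is a simple closed curve, and $N_r(\cdot)$ denotes the closed $r$-neighborhood.

For a Heegaard surface $S$, let $d_S$ be the distance in its curve graph. It satisfies $d_S(a,b)\leq 2i(a,b)+1$, where $i$ is the intersection number \cite{MM99}. A \emph{meridian} of $S$ is an essential curve which bounds a disk in one of the two handlebodies. The \emph{depth} $q_S(c)$ of an essential curve $c\subset S$ is its distance from the set of all meridians. The depth $q(S)$ of the surface is the depth of a chosen shortest essential curve on $S$.

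\begin{convention}
The letter $C$ denotes universal constants, and $C_g$ denotes constants which depend only on $g$. Both may change from line to line. We write $x\approx y$ if $|x-y|\leq C_g$. A number is \emph{large} if it exceeds a suitable constant depending only on $g$.
\end{convention}

\begin{rem}\label{rem:disks}
We use the following elementary facts about a Heegaard surface $S$.
\begin{enumerate}[i)]
\item Let $E'$ be a disk with $E'\cap S=\partial E'$, and suppose that $\partial E'$ bounds a disk $E\subset S$. Then $E\cup E'$ bounds a ball. This ball does not contain $S\setminus E$, because $S\setminus E$ carries $\pi_1(M)$. So replacing $E$ by $E'$ is an isotopy which fixes the rest of $S$. We call it a \emph{disk replacement}.
\item If an essential curve on $S$ bounds a disk whose interior meets $S$ only in curves inessential on $S$, then it is a meridian.
\item Let $S^\circ\subset S$ be a connected subsurface whose complement consists of disks, and let $c$ be an essential curve transverse to $\partial S^\circ$. Then $(c\cap S^\circ)\cup\partial S^\circ$ contains an essential curve.
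\end{enumerate}
\end{rem}

\subsection{Cells and random perturbations}\label{sec:cells}
Fix a Margulis constant so small that distinct Margulis tubes have distance at least $1$. We call a Margulis tube a \emph{tube} if its core is shorter than a universal constant, chosen so that all tubes have radius at least $2$. Let $M_0$ be the complement of the interiors of the tubes. The boundary of a tube is a flat torus whose injectivity radius is bounded below. It contains a curve of length at most $C$ which is essential in $M$.

As a manifold with boundary, $M_0$ has uniformly bounded geometry. So it has a smooth triangulation whose simplices are $C$-bilipschitz to Euclidean unit simplices, see \cite{Bow20} and compare \cite{Bre09,HM16}. We fix such a triangulation. A \emph{cell} is a closed $3$-simplex of $M_0$ or a closed tube. A ball of radius $2$ meets at most $C$ cells.

The next lemma is the averaging argument of Federer and Fleming.

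\begin{lem}\label{lem:random}
There is a random diffeomorphism $\theta$ of $M$ with the following properties.
\begin{enumerate}[i)]
\item $\theta$ is joined to the identity by an isotopy $\theta_t$ of $C$-bilipschitz diffeomorphisms whose tracks have length less than $1$.
\item Let $\tau$ be a simplex of dimension $j\leq2$, and let $Q$ be a finite union of immersed compact manifolds of dimension $l\leq2$. Then $\theta(\tau)$ is almost surely transverse to $Q$, and if $j+l\geq3$, then
\[
\mathbb{E}\big[\cH^{j+l-3}(\theta(\tau)\cap Q)\big]\leq C\,\cH^l(Q\cap N_1(\tau)).
\]
\item For each vertex $v$, the point $\theta(v)$ has a smooth density bounded by $C$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $r>0$ be a small universal constant, and let $\{x_a\}$ be a maximal $r$-separated subset of $M_0$. Color the points with $C$ colors so that balls $B(x_a,4r)$ of the same color are disjoint. For small $\xi\in\mathbb{R}^3$ let $\theta_a(\xi)$ be a diffeomorphism supported in $B(x_a,4r)$ which in normal coordinates is the translation by $\xi$ on $B(x_a,3r)$. Choose independent random vectors $\xi_a$ with a fixed smooth density, supported in a ball of radius much smaller than $r/C$. Let $\theta$ be the composition of the maps $\theta_a(\xi_a)$, ordered by color. Scaling all $\xi_a$ by $t$ gives i).

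Now fix all vectors except $\xi_a$. On $B(x_a,2r)$, the map $\theta$ is then a random translation, composed on both sides with fixed $C$-bilipschitz diffeomorphisms. So ii) and iii) follow from the corresponding statements for translations of $\mathbb{R}^3$.
\end{proof}

\subsection{Short curves and sweepouts}
If a Heegaard surface $S$ is transverse to all simplices, let $\Lambda(S)$ be its intersection with the $2$-skeleton. This is the union of a graph, whose vertices lie on the $1$-skeleton, and of circles in the interiors of $2$-simplices.

\begin{lem}\label{lem:short}
Let $S$ be a Heegaard surface.
\begin{enumerate}[i)]
\item If $S$ is transverse to all simplices, then $\Lambda(S)$ contains an essential curve.
\item $S$ contains an essential curve of length at most $C\area(S)$.
\item If two essential curves $c,c'$ are homotopic in $S$ to loops of length at most $L$, then $d_S(c,c')\leq C(L+1)$. In particular $|q_S(c)-q(S)|\leq C(L+1)$.
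\end{enumerate}
\end{lem}

\begin{proof}
If i) fails, then $\Lambda(S)$ lies in a disjoint union of disks in $S$. The complement of these disks carries $\pi_1(M)$ and lies in one cell. This is impossible since $\pi_1(M)$ is not cyclic.

For ii), use Lemma \ref{lem:random} to choose $\theta$ so that $\Lambda(\theta^{-1}S)$ has length at most $C\area(S)$, and apply i). For iii), choose $\theta$ so that the images of the two loops under $\theta^{-1}$ meet the $2$-skeleton in at most $CL$ points. By i), there is an essential curve whose intersection number with both $c$ and $c'$ is at most $CL$.
\end{proof}

\begin{prop}[Simon--Smith, Ketover]\label{prop:sweep}
There is a smooth family $\Sigma_s$, $0<s<1$, of surfaces isotopic to $\Sigma$ with $\area(\Sigma_s)\leq4\pi g$ and the following property. Let $H_1(s),H_2(s)$ be the two sides of $\Sigma_s$. As $s\to0$, the handlebody $H_1(s)$ collapses to a spine, and both the area of $\Sigma_s$ and the length of some meridian of $H_1(s)$ tend to $0$. The same holds for $H_2(s)$ as $s\to1$.
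\end{prop}

\begin{proof}
Consider the images of the standard sweepout of the splitting under smooth families of diffeomorphisms isotopic to the identity. By the theorem of Simon and Smith \cite{CDL03}, the infimum of the maximal areas of these sweepouts equals $\sum n_i\area(\Gamma_i)$ for closed embedded minimal surfaces $\Gamma_i$. Let $g_i$ be the genus of $\Gamma_i$, or its number of crosscaps if it is non-orientable. Ketover \cite{Ket19} proved
\[
\sum_{\Gamma_i\text{ orientable}}n_ig_i+\frac12\sum_{\Gamma_i\text{ non-orientable}}n_i(g_i-1)\leq g.
\]
Since $\Gamma_i$ has curvature at most $-1$, its area is at most $-2\pi\chi(\Gamma_i)$. So the infimum is less than $4\pi g$.
\end{proof}

We fix such a sweepout. By Lemma \ref{lem:short}, the shortest essential curves on the surfaces $\Sigma_s$ move in the curve graph with jumps of size at most $C_g$. They start near $\cD_1$ and end near $\cD_2$. Hence there is a continuous function $\bar q:(0,1)\to\mathbb{R}$ with
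\begin{equation}\label{eq:qbar}
\bar q(s)\approx q(\theta_t^{-1}\Sigma_s)\quad\text{for all }s,t,\theta,
\end{equation}
which is at most $C_g$ near $0$ and near $1$, and whose supremum is at least $d/2-C_g$.

\section{The depth of a level knot}\label{sec:depth}

This section contains two purely topological statements. An essential curve on a Heegaard surface is a knot in $M$, and the surface gives it a framing. Note that if two surfaces meet transversely in a curve, then they give it the same framing.

\begin{prop}[Depth is a knot invariant]\label{prop:knot}
There is a number $q_0=q_0(g)$ with the following property. Let $c\subset S$ and $c'\subset S'$ be essential curves on Heegaard surfaces which are isotopic in $M$ as framed knots. If $q_S(c)\geq q_0$, then $q_{S'}(c')=q_S(c)$.
\end{prop}

For an essential curve $\alpha$, let $d_\alpha(x,y)$ be the distance between the projections of two curves $x,y$ crossing $\alpha$ to the annulus with core $\alpha$. We use the following results.
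\begin{enumerate}[(1)]
\item If $d_\alpha(x,y)$ is large, then every geodesic from $x$ to $y$ in the curve graph contains a curve which does not cross $\alpha$. For fixed $x,y$, the number $d_\alpha(x,y)$ is bounded independently of $\alpha$ \cite{MM00}.
\item The set of meridians of a handlebody is $C_g$-quasi-convex \cite{MM04}. By (1), its projection to the annulus with core $\alpha$ therefore has diameter at most $C_g$ if its distance from $\alpha$ is large.
\item If a Heegaard splitting of genus $g$ of a closed orientable $3$-manifold has distance greater than $2g$, then every Heegaard surface of genus $g$ in this manifold is isotopic to it \cite{ST06}.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:knot}]
Let $\mathcal{E}_1,\mathcal{E}_2$ and $\mathcal{E}_1',\mathcal{E}_2'$ be the sets of meridians of the two sides of $S$ and of $S'$. Let $T,T'$ be the Dehn twists about $c,c'$. Regluing along $S$ by $T^n$ is the same as $1/n$-surgery on the framed knot $c$, up to a sign. So the resulting manifold has two Heegaard splittings of genus $g$, with sets of meridians
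\[
(\mathcal{E}_1,\,T^n\mathcal{E}_2)\quad\text{and}\quad(\mathcal{E}_1',\,T'^{\pm n}\mathcal{E}_2').
\]

Choose $q_0\geq g+2$ so that (2) applies to $c$. Then there is a number $K$, independent of $n$, with
\begin{equation}\label{eq:twist}
d_c(a,b)\geq n-K\quad\text{for all }a\in\mathcal{E}_1,\ b\in T^n\mathcal{E}_2.
\end{equation}
By (1), for sufficiently big $n$ the first splitting has distance at least $2q_0-2>2g$. By (3) there is a homeomorphism $\phi_n:S\to S'$ which maps the first pair of sets to the second, possibly exchanging the two entries.

We claim that $\alpha=\phi_n(c)$ equals $c'$ if $n$ is sufficiently big. Fix $a\in\mathcal{E}'_1$ and $b\in\mathcal{E}'_2$. Fix also a finite set $\mathcal{B}$ consisting of $c'$ and of curves which fill $S'\setminus c'$. Each curve in $\mathcal{B}$ is fixed by $T'$. If $\alpha\neq c'$, then $\alpha$ crosses some $\beta\in\mathcal{B}$, and
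\[
d_\alpha(a,T'^{\pm n}b)\leq d_\alpha(a,\beta)+d_{T'^{\mp n}\alpha}(\beta,b).
\]
By (1), the right hand side is bounded independently of $n$ and $\alpha$. By \eqref{eq:twist}, the left hand side is at least $n-K$. This proves the claim.

Since $T$ fixes $c$ and $T'$ fixes $c'$, we conclude that the distances from $c$ to $\mathcal{E}_1,\mathcal{E}_2$ agree, in some order, with the distances from $c'$ to $\mathcal{E}'_1,\mathcal{E}'_2$.
\end{proof}

Disjoint Heegaard surfaces need not be parallel, since a spine can be pushed into a handlebody in many knotted ways. However, the following holds.

\begin{lem}\label{lem:incompr}
Let $S$ be isotopic to $\Sigma$, and let $V$ be one of its sides. Let $V'\subset\inte V$ be a handlebody bounded by a Heegaard surface. Then $S$ is incompressible in $V\setminus V'$.
\end{lem}

\begin{proof}
Suppose not. Cut $V$ along a compressing disk which misses $V'$, keep the component containing $V'$, and repeat as long as possible. We obtain a handlebody $V''$ of genus less than $g$, with $V'\subset V''\subset\inte V$, whose boundary is incompressible in $V''\setminus V'$. It is not a ball, since $V'$ carries $\pi_1(M)$.

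As $d\geq2$, the surface $S$ is a strongly irreducible Heegaard surface of $M\setminus\inte V''$, and neither of its sides there is a product. By Casson and Gordon \cite{CG87}, the boundary of a manifold with such a splitting is incompressible. So $\partial V''$ is a closed incompressible surface in the handlebody $M\setminus\inte V'$, which is impossible.
\end{proof}

\section{Wide product regions}\label{sec:wide}

The goal of this section is the following more precise version of Theorem \ref{thm:wide}.

\begin{prop}\label{prop:parallel}
If $d$ is large, then $M$ contains at least $d/C_g$ mutually parallel surfaces isotopic to $\Sigma$ such that no cell meets two of them.
\end{prop}

For a surface $S$, let $Z(S)$ be the union of the cells which meet $S$. It contains $S$ in its interior.

\subsection{Tame surfaces}

\begin{definition}
A Heegaard surface $S$ which is transverse to all simplices is \emph{$w$-tame} if the following holds.
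\begin{enumerate}[i)]
\item $\Lambda(S)$ has length at most $w$, and it has at most $w$ vertices, edges and circles.
\item For each tube $T$, every component of $S\cap\partial T$ is essential in $\partial T$.
\end{enumerate}
\end{definition}

Each cell which meets $S$ also meets $\Lambda(S)$. So a $w$-tame surface meets at most $Cw$ cells.

\begin{lem}\label{lem:tame}
There is a number $w=w(g)$ with the following property. If $\bar q(s)$ is large, then there are a diffeomorphism $\theta$ as in Lemma \ref{lem:random} and a $w$-tame surface $S$ with $q(S)\approx\bar q(s)$ which is obtained from $\theta^{-1}\Sigma_s$ by disk replacements. The surfaces $S$ and $\theta^{-1}\Sigma_s$ share a connected subsurface whose complement in both consists of disks.
\end{lem}

\begin{proof}
By Lemma \ref{lem:random}, we can choose $\theta$ so that for $S'=\theta^{-1}\Sigma_s$, the set $\Lambda(S')$ has length at most $C_g$ and at most $C_g$ vertices. Since $q(S')$ is large, no curve in $\Lambda(S')$ is a meridian by Lemma \ref{lem:short}.

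First consider a circle in the interior of a $2$-simplex which is innermost there. It is not a meridian, so it is inessential in $S'$, and we can remove it by a disk replacement. The new disk lies in the interior of a cell. We remove all circles in this way.

At most $C_g$ curves on the boundaries of tubes remain. We remove those which are inessential in their torus in the same way, starting with innermost ones. Each new disk is a parallel copy of a disk in a flat torus whose boundary has length at most $C_g$. So it adds at most $C_g$ to the length and to the complexity of $\Lambda$. The resulting surface $S$ is $w$-tame for some $w=w(g)$.

All replacements were made along disjoint curves of $S'$, of total length at most $C_g$. So $S$ and $S'$ share a subsurface as claimed. By Remark \ref{rem:disks} iii), this subsurface contains an essential curve of length at most $C_g$. It has the same depth on both surfaces, and hence $q(S)\approx q(S')\approx\bar q(s)$.
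\end{proof}

From now on \emph{tame} means $w$-tame for this number $w$.

\begin{lem}\label{lem:count}
Consider a family of tame surfaces whose depths are large and have large pairwise differences. Then each cell meets at most $C_g$ of these surfaces.
\end{lem}

\begin{proof}
We associate to each cell $\Delta$ a list of at most $C_g$ framed knots, such that for every tame surface $S$ meeting $\Delta$, some essential curve in $\Lambda(S)$ is on the list. Such a curve has depth $\approx q(S)$ by Lemma \ref{lem:short}. So by Proposition \ref{prop:knot}, no knot on the list can occur for two surfaces of the family, and the lemma follows.

Call a tube \emph{big} if its meridional slope has length greater than $w$. If $\Delta$ is a big tube, then each component of $S\cap\partial\Delta$ is essential in $M$, and hence in $S$. It has the framing of $\partial\Delta$, and there are at most $C_g$ slopes of length at most $w$.

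A tube which is not big has two independent slopes of length at most $C_g$, so it meets at most $C_g$ cells. Now let $\Delta$ be a simplex or a tube which is not big. Remove the interiors of the big tubes from $S$, and let $S^\circ$ be a component of the rest which meets $\Delta$. Then $S^\circ$ lies in a set of at most $C_g$ cells which depends only on $\Delta$. It contains an essential curve in $\Lambda(S)$: take a boundary curve if there is one, and otherwise apply Lemma \ref{lem:short} i).

This curve consists of at most $w$ arcs in $2$-simplices. Its isotopy class is determined by the combinatorial pattern of these arcs. So is its framing, since $S$ is transverse to all simplices. There are at most $C_g$ such patterns.
\end{proof}

\subsection{Markers}
To record on which side of a moving surface a given tame surface lies, we thicken the latter.

\begin{lem}\label{lem:marker}
Let $S$ be a tame surface of large depth. Then there is an embedding $S\times[-1,1]\to\inte Z(S)$ which is locally $C_g$-bilipschitz for a product metric, and whose levels $S_u$ are isotopic to $S$ and satisfy $q(S_u)\approx q(S)$.
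\end{lem}

\begin{proof}
Choose an essential curve $\lambda\subset\Lambda(S)$. It has depth at least $2$. Suppose that the intersection of $S$ with some cell is compressible in that cell. The boundary of a compressing disk misses $\lambda$, so it is inessential in $S$. The corresponding disk replacement deletes a nonempty part of $\Lambda(S)$ and keeps $\lambda$. After finitely many steps, $S$ meets each simplex in disks, and each tube in meridian disks or in boundary parallel annuli.

Meridian disks occur only in tubes which are not big, and these tubes have geometry bounded in terms of $g$. In these tubes and in the $3$-simplices there are at most $C_g$ isotopy types of such systems of pieces, and we put them in standard position. The annuli in a big tube $T$ have circumference at most $C_g$, and there are at most $w$ of them. We place them at evenly spaced depths in the unit collar of $\partial T$ in $T$.

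After smoothing, the surface has a product neighborhood as required. Each level contains a copy of $\lambda$ of length at most $C_g$, so $q(S_u)\approx q(S)$.
\end{proof}

We call this embedding a \emph{marker} of depth $q(S)$. Let $A=A(g)$ be an upper bound for the areas of all surfaces $\theta_t^{-1}\Sigma_s$. Given a smooth Heegaard surface $S'$ of area at most $A$, call a level $S_u$ with $|u|<1$ \emph{good} if it is transverse to $S'$ and if $S_u\cap S'$ has length less than $L$. By the coarea formula we can fix $L=L(g)$ so that good levels always exist.

\begin{lem}\label{lem:side}
There is a number $D=D(g)$ with the following property. Consider a marker of depth $q\geq D$ and a smooth Heegaard surface $S'$ with $\area(S')\leq A$ and $|q(S')-q|\geq D$.
\begin{enumerate}[i)]
\item For each good level $S_u$, all curves in $S_u\cap S'$ are inessential in $S_u$. So $S_u\setminus S'$ has a unique component of genus $g$, called its \emph{main part}.
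\item If $q(S')\geq D$, then these curves are also inessential in $S'$.
\item The main parts of all good levels lie on the same side of $S'$.
\end{enumerate}
\end{lem}

\begin{proof}
A curve of $S_u\cap S'$ which is essential in $S_u$ has depth $\approx q$ there. If it were also essential in $S'$, it would have depth $\approx q(S')$ in $S'$. For large $D$ this contradicts Proposition \ref{prop:knot}. So if there are curves essential in $S_u$, they bound disks in $S'$. An innermost one is a meridian of $S_u$ by Remark \ref{rem:disks} ii), which is impossible as $q$ is large. This shows i). The same innermost disk argument, with the surfaces exchanged, shows ii).

For iii), suppose that the main parts of two good levels $S_u$ and $S_{u'}$ lie on different sides, where $u<u'$. By i), we can cap off the surface $S'\cap(S\times[u,u'])$ with disjoint disks lying just outside of $S\times[u,u']$. A path in $S\times[u,u']$ between the two main parts meets $S'$ an odd number of times, and it extends to the ends of the marker without meeting the caps. So some component $S^*$ of the capped surface separates the two ends of the marker.

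Then $S^*$ has genus at least $g$. It was obtained by capping off a subsurface $S^\circ\subset S'$, so it has genus exactly $g$, and $S'\setminus S^\circ$ consists of disks. A surface of genus $g$ which separates the ends of $S\times[-1,1]$ is incompressible. Hence $S^*$ is isotopic in the marker to a level.

By Lemma \ref{lem:short} ii) and Remark \ref{rem:disks} iii), there is a curve $c\subset S^\circ$ of length at most $C_g$ which is essential in $S'$ and in $S^*$. The isotopy takes $c$ to a curve on $S_0$ which is homotopic to the projection of $c$. This projection has length at most $C_g$, so $q_{S^*}(c)\approx q$ by Lemma \ref{lem:short} iii). On the other hand $q_{S'}(c)\approx q(S')$, and the two surfaces give $c$ the same framing. This again contradicts Proposition \ref{prop:knot}.
\end{proof}

We say that the marker \emph{lies on} the side of $S'$ found in iii). A good level stays good when $S'$ is moved slightly. So this side is constant along any isotopy of $S'$ during which the hypotheses hold.

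\subsection{Parallel surfaces}

\begin{proof}[Proof of Proposition \ref{prop:parallel}]
\textbf{Step 1 (Two markers):} By Lemma \ref{lem:tame} there is a tame surface $S_a$ of depth $q_a\approx d/10$. There are also at least $d/C_g$ tame surfaces with depths in $[d/4,d/3]$ whose pairwise differences are large. By Lemma \ref{lem:count}, at most $C_g$ of them meet a cell of $Z(S_a)$. Let $S_b$ be one of the others, and let $q_b$ be its depth.

The markers of $S_a$ and $S_b$ are disjoint. Let $W$ be the union of the two markers and the region between them. Its complement consists of two handlebodies bounded by Heegaard surfaces. Neither of them lies in a ball, so $W$ is irreducible. As $\pi_1(W)$ is infinite, $W$ is aspherical.

\textbf{Step 2 (A time interval between the markers):} By \eqref{eq:qbar}, there is $D'=D'(g)$ such that Lemma \ref{lem:side} applies to the first marker and all surfaces $\theta_t^{-1}\Sigma_s$ whenever $s$ lies outside of
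\[
I_a=\{s\mid |\bar q(s)-q_a|\leq D'\}.
\]
Define $I_b$ in the same way. The sets $I_a,I_b$ are compact and disjoint. For $s\notin I_a$, define $\epsilon_a(s)\in\{1,2\}$ by requiring that the first marker lies on the side $H_{\epsilon_a(s)}(s)$. Define $\epsilon_b$ likewise. Both functions are locally constant.

Near $s=0$ we have $\epsilon_a=\epsilon_b=2$. Indeed, choose a level of the marker transverse to the spine to which $H_1(s)$ collapses. For small $s$, nearby levels meet $H_1(s)$ in a subset of a union of small disks, and some of these levels are good since $\area(\Sigma_s)\to0$. In the same way, $\epsilon_a=\epsilon_b=1$ near $s=1$.

Finitely many components of $(0,1)\setminus(I_a\cup I_b)$ have one endpoint in $I_a$ and the other in $I_b$. Between two consecutive such components, as well as before the first and after the last, only one of the sets $I_a,I_b$ is visited. So only one of $\epsilon_a,\epsilon_b$ can change there. Consequently there is such a component $I$ on which $\epsilon_a\neq\epsilon_b$. By continuity, $\bar q(I)=(q_a+D',q_b-D')$.

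\textbf{Step 3 (A homotopy class in $W$):} Let $S'=\theta_t^{-1}\Sigma_s$ for some $s\in I$. Let $U$ be a finite set of good levels which contains at least one level of each marker. By Lemma \ref{lem:side}, $S'$ meets these levels in curves which are inessential in both surfaces. Disk replacements along innermost curves move $S'$ to a surface $S'_U$ disjoint from the levels in $U$.

These moves preserve the component of genus $g$ of $S'\setminus\bigcup U$, up to a collar of its boundary. They do not change the sides on which the main parts lie, since a main part is not contained in a ball. As $\epsilon_a\neq\epsilon_b$, the surface $S_U'$ lies in $W$ and separates its two boundary components.

Since $W$ is aspherical, the homotopy class of $S'_U$ in $W$ is determined by any connected subsurface whose complement consists of disks. Comparing $U$ and $U'$ with $U\cup U'$, we see that this class does not depend on $U$. So it is locally constant in $(s,t)$. Since $I$ is connected and $\theta_0$ is the identity, we obtain a single homotopy class for all $s\in I$ and all $\theta$.

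\textbf{Step 4 (Selection):} Apply Lemma \ref{lem:tame} at times $s\in I$ to obtain at least $d/C_g$ tame surfaces whose depths have large pairwise differences. By Lemma \ref{lem:count}, each of them shares a cell with at most $C_g$ others, and at most $C_g$ of them share a cell with $S_a$ or $S_b$. So we can select $m\geq d/C_g$ surfaces $S_1,\dots,S_m$ such that no cell meets two of $S_a,S_b,S_1,\dots,S_m$.

Each $S_j$ misses both markers, and it shares a subsurface of genus $g$ with a surface $\theta^{-1}\Sigma_s$, where $s\in I$. Therefore $S_j$ lies in $W$ and belongs to the homotopy class from Step 3. In particular it separates the two boundary components of $W$. By Lemma \ref{lem:incompr}, applied to both sides, $S_j$ is incompressible in $W$. Finally, disjoint homotopic incompressible surfaces in an irreducible $3$-manifold are parallel \cite{Wal68}.
\end{proof}

We number the surfaces $S_1,\dots,S_m$ so that each one separates its predecessors from its successors.

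\begin{proof}[Proof of Theorem \ref{thm:wide}]
Take the region between $S_1$ and $S_m$. A path from $S_1$ to $S_m$ meets at least $m$ cells. Without increasing its length $\ell$ outside of the tubes, we may assume that it visits each tube at most once. Distinct tubes have distance at least $1$, so the path then meets at most $C(\ell+1)$ cells.
\end{proof}

We shall use the product region in the following form. By a \emph{spine} we mean a graph which is ambient isotopic to a spine of $H_1$ or of $H_2$. Its complement is then isotopic to the interior of the other handlebody.

\begin{cor}\label{cor:graphs}
If $d$ is large, then there are $m\geq d/C_g$ connected subgraphs $G_1,\dots,G_m$ of the $1$-skeleton, with pairwise disjoint $1$-neighborhoods, which have the following property. Let $i\neq j$, and let $\theta,\theta'$ be diffeomorphisms as in Lemma \ref{lem:random}. Then every neighborhood of $\theta G_i$ contains a spine $\Gamma$ which is disjoint from $\theta'G_j$ and such that
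\[
\pi_1(\theta'G_j)\to\pi_1(M\setminus\Gamma)
\]
is surjective.
\end{cor}

\begin{proof}
A path from $Z(S_i)$ to $Z(S_j)$ crosses all surfaces strictly between $S_i$ and $S_j$. A path of length $2$ meets at most $C$ cells. So after keeping only every $C$-th surface, we may assume that the sets $Z_j=Z(S_j)$ have pairwise distances greater than $2$. Let $G_j$ be the $1$-skeleton of $Z_j$. It is connected and carries $\pi_1(Z_j)$.

Let $V$ be the side of $S_i$ which does not contain $S_j$. Push a spine $\Gamma_0$ of $V$ into a thin collar of $S_i$, so that it lies in $\inte Z_i$. Since $S_j$ is parallel to $S_i$, the map $\pi_1(S_j)\to\pi_1(M\setminus\Gamma_0)$ is surjective. Hence so is $\pi_1(G_j)\to\pi_1(M\setminus\Gamma_0)$.

By general position, $\Gamma_0$ misses the cores of the tubes and the dual $1$-skeleton. So an isotopy supported in $Z_i$ moves it into any given neighborhood of $G_i$. Put $\Gamma=\theta\Gamma_0$. The graphs $\theta G_j$ and $\theta'G_j$ are homotopic in $N_1(G_j)$, which misses $\Gamma$.
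\end{proof}

\section{Enclosing a polyhedron}\label{sec:enclose}

In this section we show that a suitable polyhedron in a cover of a domain can be enclosed by a surface whose area depends only on the rank of the cover. The Heegaard splitting plays no role here.

A \emph{barrier} is a compact connected domain $\Omega\subset M$ with nonempty smooth boundary of mean curvature at least $-1$. The mean curvature is the sum of the principal curvatures, with the sign which makes it positive for balls.

Let $K$ be a finite union of immersed nondegenerate geodesic triangles in a hyperbolic $3$-manifold. Near each of its points, $K$ is a cone over a finite union of geodesic arcs in $S^2$, called the \emph{link}. We say that $K$ is \emph{taut} if no component of any link is contained in an open hemisphere.

\begin{prop}\label{prop:enclose}
Let $\Omega$ be a barrier, and let $\hat\Omega\to\Omega$ be a connected cover whose fundamental group is nontrivial and generated by $k$ elements. Let $K\subset\inte\hat\Omega$ be taut. Then there is a compact smooth domain $\hat E\subset\inte\hat\Omega$ which contains $K$ in its interior and satisfies
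\[
\area(\partial\hat E)\leq17k.
\]
\end{prop}

Let $X$ be the completion of $\hat\Omega\setminus K$ in its path metric.

\begin{lem}\label{lem:cat}
The spaces $\Omega$ and $X$ are locally $\CAT(-3/4)$.
\end{lem}

\begin{proof}
By Alexander, Berg and Bishop \cite{ABB93}, a Riemannian $3$-manifold with boundary is locally $\CAT(\kappa)$ if the interior has curvature at most $\kappa$, and the boundary has Gauss curvature at most $\kappa$ wherever both principal curvatures $\kappa_1,\kappa_2$ are nonpositive. At such a point of $\partial\Omega$ we have $\kappa_1+\kappa_2\geq-1$. So the Gauss curvature $-1+\kappa_1\kappa_2$ is at most $-3/4$. This proves the claim for $\Omega$, and for the points of $X$ which do not lie over $K$.

Near a point over $K$, the space $X$ is a hyperbolic cone over the path completion $\bar Y$ of a component $Y$ of $S^2\setminus\mathcal{L}$, where $\mathcal{L}$ is the link. The space $\bar Y$ is a spherical surface with polygonal boundary, so it is locally $\CAT(1)$. By \cite[II.3.14 and II.5.4]{BH99}, it suffices to show that $\bar Y$ has no closed geodesic of length less than $2\pi$.

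The image in $S^2$ of such a geodesic lies in an open hemisphere $O$. As $K$ is taut, the set $\mathcal{L}\cup(S^2\setminus O)$ is connected. So each component of $O\setminus\mathcal{L}$ is simply connected. Central projection maps it to a simply connected polygonal domain in the Euclidean plane, whose completion is $\CAT(0)$. The projection preserves straight segments and the condition that an angle is at least $\pi$. So it maps our geodesic to a closed local geodesic in a $\CAT(0)$ space, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:enclose}]
\textbf{Step 1 (A surface of small genus):} By Lemma \ref{lem:cat}, $\Omega$ is aspherical and $\pi_1(\Omega)$ is word hyperbolic. So $\Omega$ is irreducible and atoroidal, with nonempty boundary. By Thurston's hyperbolization theorem \cite{Thu82}, its interior carries a complete hyperbolic metric.

The tameness theorem \cite{Ago04,CG06} states that a complete hyperbolic $3$-manifold with finitely generated fundamental group is the interior of a compact manifold. This applies to $\inte\hat\Omega$. So there is a compact submanifold $N\subset\inte\hat\Omega$ which contains $K$ in its interior and whose inclusion is a homotopy equivalence.

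No component of $\partial N$ is a sphere, and the sum of their genera is at most $b_1(N)\leq k$. Choose a triangulation with one vertex on each component. There are at most $4k$ triangles in total.

\textbf{Step 2 (Straightening):} We view $\partial N$ as a subset of $X$. The universal cover of each component of $X$ is $\CAT(-3/4)$. Replace each edge by the local geodesic homotopic to it with fixed endpoints.

By Reshetnyak's theorem \cite{Res68}, a geodesic triangle in a $\CAT(-3/4)$ space is the boundary of a $1$-Lipschitz map from its solid comparison triangle. The comparison triangle has area less than $4\pi/3$. We thus obtain a Lipschitz map $z:\partial N\to X$, homotopic to the inclusion, with
\[
\area(z)\leq\tfrac{16}{3}\pi k<17k.
\]

\textbf{Step 3 (Pushing off):} Let $K^1$ be the $1$-skeleton of a geodesic triangulation of $K$, and let $\varepsilon>0$ be small. Away from the points over $K^1$, the space $X$ is a smooth manifold with boundary. Choose a compactly supported vector field on this manifold which nowhere points outward. We require that it points strictly inward over $K\setminus N_\varepsilon(K^1)$, and at all points of $\partial\hat\Omega$ met by the homotopy from $\partial N$ to $z$.

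Apply the flow of this field for a short time to the whole homotopy, and project to $\hat\Omega$. We obtain a Lipschitz cycle $z'$, of area arbitrarily close to that of $z$, which is homotopic to $\partial N$ in $\inte\hat\Omega$ by a homotopy missing $K\setminus N_\varepsilon(K^1)$.

The cycle $z'$ bounds a unique compactly supported integer valued function $\nu$ on $\inte\hat\Omega$, its winding number. The total variation of $\nu$ is at most $\area(z')$, and $\nu=1$ near $K\setminus N_\varepsilon(K^1)$. For small $\varepsilon$, the set $\{\nu\geq1\}\cup N_{2\varepsilon}(K^1)$ therefore has perimeter less than $17k$ and contains a neighborhood of $K$. Mollify its characteristic function, and use the coarea formula to choose a regular superlevel set $\hat E$ with $\area(\partial\hat E)\leq17k$.
\end{proof}

\section{Proof of the lifting theorem}\label{sec:lift}

We now combine Corollary \ref{cor:graphs} and Proposition \ref{prop:enclose}. Let $G_1,\dots,G_m$ be the graphs from the corollary. We shall prove the conclusion of Theorem \ref{thm:lift} whenever $m\geq C_0k$, for a universal constant $C_0$. As $m\geq d/C_g$ for large $d$, this suffices.

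Choose a vertex $v_j$ of each $G_j$, and let $p_j$ be the density of $\theta(v_j)$. The supports of these densities are disjoint. So there is a universal $\kappa>0$ such that the smooth function $\psi=\kappa\sum_jp_j$ takes values in $[0,1]$. For a set $E\subset M$ of finite perimeter put
\[
\cF(E)=\Per(E)+\int_E\psi=\Per(E)+\kappa\sum_j\bbP\big(\theta(v_j)\in E\big).
\]
The second term measures how much of the product region is filled by $E$. By Lemma \ref{lem:random}, every finite union $Q$ of immersed compact surfaces in $M$ satisfies
\begin{equation}\label{eq:hit}
\sum_j\bbP(\theta G_j\cap Q\neq\emptyset)\leq C\area(Q).
\end{equation}

\begin{lem}\label{lem:barrier}
Let $P\subset M$ be compact and connected, and let $F$ be a set of finite perimeter which contains a neighborhood of $P$. If $m>C\cF(F)$, then there are a barrier $\Omega$ with $P\subset\inte\Omega$, an index $i$ and a diffeomorphism $\theta$ as in Lemma \ref{lem:random} such that $\theta G_i\cap\Omega=\emptyset$.
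\end{lem}

\begin{proof}
Choose $r>0$ smaller than the injectivity radius of $M$ and such that $N_{2r}(P)\subset F$. Let $f\geq0$ be a smooth function which is supported in $N_{2r}(P)$ and is very big on $N_r(P)$. Let $\Omega$ minimize
\[
J(E)=\cF(E)-\int_Ef
\]
among all sets of finite perimeter. Since $F$ contains the support of $f$, we have $\cF(\Omega)\leq\cF(F)$. By the regularity theory for prescribed mean curvature (see \cite{Mag12}), $\Omega$ is a smooth domain whose boundary has mean curvature $f-\psi\geq-1$.

Let $B$ be a ball of radius $r$ about a point of $P$. There is a radial vector field on $B$ of norm at most $1$ which is the unit normal on $\partial B$ and has divergence at most $C/r+C$. The divergence theorem gives
\[
J(\Omega\cup B)\leq J(\Omega)+\int_{B\setminus\Omega}(C/r+C+\psi-f).
\]
So $B\subset\Omega$ if $f$ is big enough. We replace $\Omega$ by its component containing $P$.

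If the connected graph $\theta G_j$ meets $\Omega$, then $\theta(v_j)\in\Omega$ or $\theta G_j$ meets $\partial\Omega$. By \eqref{eq:hit},
\[
\sum_j\bbP(\theta G_j\cap\Omega\neq\emptyset)\leq C\cF(\Omega)<m.
\]
So some $\theta G_i$ misses $\Omega$. In particular $\partial\Omega\neq\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
\textbf{Step 1 (Reducing the problem):} If $\rho(F_k)$ is cyclic, we lift a generator to $\pi_1(H_1)$, and b) holds. Otherwise let $a_1,\dots,a_k$ be the images of a basis of $F_k$, with $a_1\neq1$. The centralizer of $a_1$ is cyclic. So after an automorphism of $F_k$, we may assume that each other $a_j$ is trivial or does not commute with $a_1$. We let $\sigma$ send the generators with trivial image to $1$, and discard them. Thus $k\geq2$, and no $a_j$ with $j\geq2$ preserves the axis of $a_1$ in $\bbH^3$.

Choose a point $o$ on this axis such that no point $a_j^{\pm1}o$ with $j\geq2$ lies on it. We use the image of $o$ as the basepoint of $M$. For $\gamma\in\pi_1(M)$, let $e_\gamma$ be the geodesic loop which is the image of the segment $[o,\gamma o]$.

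\textbf{Step 2 (A sequence of polyhedra):} Let $P_0\subset M$ be the union of the images of the $4(k-1)$ nondegenerate triangles with vertices
\[
o,\quad a_1^{\pm1}o,\quad a_j^{\pm1}o\qquad(j\geq2).
\]
By Scott's theorem \cite{Sco73}, the group $\rho(F_k)$ is finitely presented. So the kernel of $\rho$ is normally generated by finitely many words. For each such word, let $\gamma_1,\gamma_2,\dots$ be the images of its initial subwords, and list the triangles with vertices $o,\gamma_{l-1}o,\gamma_lo$ in this order. Adding the images of all listed triangles one at a time gives connected sets
\[
P_0\subset P_1\subset\dots\subset P_n.
\]
Two sides of each triangle map to loops $e_{a_j}^{\pm1}$ or to sides of earlier triangles. A degenerate triangle is the union of these two sides and adds nothing.

Suppose that $\Omega$ is a barrier with $P_l\subset\inte\Omega$. The loops $e_{a_j}$ define a homomorphism
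\[
\tilde\rho:F_k\to\pi_1(\Omega)
\]
which lifts $\rho$. Let $\pi:\hat\Omega\to\Omega$ be the cover corresponding to the image of $\tilde\rho$, with basepoint $\hat o$. By induction, all sides of the triangles in $P_l$ represent elements of this image. So each triangle lifts to $\hat\Omega$ with all vertices at $\hat o$. Let $K$ be the union of these lifts. Then $\pi(K)=P_l$.

We claim that $K$ is taut. A point of a nondegenerate triangle which is not a vertex contributes to the link a connected set containing a pair of antipodal points. So we only have to consider the arcs contributed by the corners, all of which lie in the link of $\hat o$.

The corners at $o$ of the initial triangles form a connected set which contains the initial directions of all loops $e_{a_j}^{\pm1}$. Two of these directions are antipodal, because $o$ lies on the axis of $a_1$. Each other corner of an initial triangle contains one of these directions. Each corner of a later triangle contains the direction of a side which is already present, so it meets the link built before. The claim follows by induction.

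\textbf{Step 3 (The inductive step):} Suppose that a) holds for no lift of $\rho$. We show that for a universal constant $C_1$, each $P_l$ has a neighborhood $F_l$ with
\begin{equation}\label{eq:ind}
\cF(F_l)\leq C_1k.
\end{equation}
A geodesic triangle has area less than $\pi$. So the image in $M$ of a thin neighborhood of a triangle has $\cF\leq7$. This gives \eqref{eq:ind} for $l=0$.

Assume \eqref{eq:ind} for some $l<n$. If $C_0$ is big compared with $C_1$, then Lemma \ref{lem:barrier} gives a barrier $\Omega$ with $P_l\subset\inte\Omega$ which misses a graph $\theta G_i$. By Step 2 and Proposition \ref{prop:enclose}, there is a compact domain $\hat E\subset\hat\Omega$ containing $K$ in its interior, with $\area(\partial\hat E)\leq17k$. The set $E=\pi(\hat E)$ is a neighborhood of $P_l$. Its boundary lies in $Q=\pi(\partial\hat E)$, so $\Per(E)\leq17k$.

We claim that for every $j\neq i$ and every $\theta'$,
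\begin{equation}\label{eq:dich}
\theta'(v_j)\in E\quad\Longrightarrow\quad\theta'G_j\cap Q\neq\emptyset.
\end{equation}
Otherwise the connected graph $G=\theta'G_j$ lies in $E\subset\Omega$. Some component of $\pi^{-1}(G)$ meets $\hat E$ but misses $\partial\hat E$. This component lies in the compact set $\hat E$, so it is a finite cover of $G$. Hence a conjugate of $\tilde\rho(F_k)$ contains a finite index subgroup of the image of $\pi_1(G)$ in $\pi_1(\Omega)$.

By Corollary \ref{cor:graphs} there is a spine $\Gamma$, so close to $\theta G_i$ that it misses $\Omega$, such that $\pi_1(G)$ surjects onto $\pi_1(M\setminus\Gamma)$. Therefore the composition
\begin{equation}\label{eq:sigma}
\sigma:F_k\xrightarrow{\ \tilde\rho\ }\pi_1(\Omega)\longrightarrow\pi_1(M\setminus\Gamma)
\end{equation}
has image of finite index. An ambient isotopy identifies $M\setminus\Gamma$ with the interior of $H_1$ or $H_2$. This makes $\sigma$ a lift of a conjugate of $\rho$. Since $\iota_1,\iota_2$ are surjective, a conjugate of $\sigma$ lifts $\rho$ itself. So a) holds, contrary to our assumption. This proves \eqref{eq:dich}.

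From \eqref{eq:dich} and \eqref{eq:hit} we obtain
\[
\cF(E)\leq17k+\kappa\big(1+C\area(Q)\big)\leq Ck,
\]
where the summand $1$ accounts for $j=i$. This bound does not involve $C_1$. Let $F_{l+1}$ be the union of $E$ with a thin neighborhood of the next triangle. Then $\cF(F_{l+1})\leq Ck+7$, which gives \eqref{eq:ind} for a suitable choice of $C_1$.

\textbf{Step 4 (Conclusion):} By \eqref{eq:ind} and Lemma \ref{lem:barrier}, there is a barrier $\Omega$ which contains $P_n$ and misses some graph $\theta G_i$. By Corollary \ref{cor:graphs} it misses a spine $\Gamma$. As before, \eqref{eq:sigma} defines a lift $\sigma$ of $\rho$. The triangles of $P_n$ provide null-homotopies in $\Omega$ for all the chosen relations. So $\ker\sigma=\ker\rho$, and b) holds.
\end{proof}

\section{Rank, subgroups and surfaces}\label{sec:cons}

It remains to deduce the other two theorems. We use that a subgroup of index $n$ in the free group $F_g$ has rank $n(g-1)+1$. Note also that a subgroup of finite index in $\pi_1(M)$ is not free, being the fundamental group of a closed aspherical $3$-manifold.

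\begin{proof}[Proof of Theorem \ref{thm:rank}]
Put $R=(2g-2)/c$, with $c$ as in Theorem \ref{thm:lift}. Let $k\leq2g-2$, let $\rho:F_k\to\pi_1(M)$ be a homomorphism, and let $\sigma$ be its lift. In case b), the group $\rho(F_k)$ is free, and in particular it is a proper subgroup.

In case a), the index $n$ of $\sigma(F_k)$ satisfies $n(g-1)+1\leq k\leq2g-2$. So $n=1$, and both $\sigma$ and $\rho$ are surjective. Then $k\geq g$. By Nielsen's theorem \cite{LS77}, some basis of $F_k$ is mapped by $\sigma$ to a basis of $\pi_1(H_i)$ followed by $k-g$ trivial elements. All three statements follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cons}]
Part i) is immediate from Theorem \ref{thm:lift}.

For ii), the splitting of $M$ lifts to a splitting of the cover of genus $n(g-1)+1$. So the rank $k$ of the cover is at most $n(g-1)+1\leq cd$. Apply Theorem \ref{thm:lift} to a homomorphism $\rho:F_k\to\pi_1(M)$ whose image is the fundamental group of the cover. Case b) is impossible. So $\sigma(F_k)$ has finite index, and this index is at least $n$. Hence $k\geq n(g-1)+1$.

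For iii), triangulate the surface with one vertex and straighten the map. Its image is then a union of $4h-2$ possibly degenerate geodesic triangles, of total area less than $4\pi h$. If $c$ is small, then by \eqref{eq:hit} the image misses some graph $\theta G_i$. By Corollary \ref{cor:graphs} it misses a spine. So up to homotopy, the map factors through a handlebody, and hence through a graph.

Make the map to the graph transverse to the midpoints of the edges. Each curve in the preimage of a midpoint is killed. If one of them is essential, we are done. Otherwise the complement of these curves has a component of genus $h$ which maps into a tree, and then every curve is killed.
\end{proof}

\end{document}
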